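\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Wandering Intervals of Maps with Asymmetric Turning Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A turning point of an interval map is asymmetric if its left and right orders differ. We prove that a wandering interval of a continuous, piecewise $C^2$, non-flat map, whose asymmetric points are all turning points, must accumulate on at least two of them. In particular, unimodal maps with arbitrary one-sided orders $\alpha,\beta\ge1$ have no wandering intervals. The number two is optimal: for all $1\le\alpha<\beta$ we construct a map with a wandering interval and exactly two asymmetric turning points, both of orders $(\alpha,\beta)$.
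\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since Denjoy's work on circle diffeomorphisms, the topological classification of one-dimensional systems has depended on excluding wandering intervals. Guckenheimer \cite{G} excluded them for unimodal maps with negative Schwarzian derivative and a quadratic critical point. After the work of Yoccoz \cite{Y}, de Melo and van Strien \cite{MS89}, Lyubich \cite{L}, and Blokh and Lyubich \cite{BL}, the result was extended to all $C^2$ maps with non-flat critical points by Martens, de Melo and van Strien \cite{MMS}.

These theorems assume that a critical point has the same order on its two sides. The assumption is used at a central step: a neighborhood of a turning point that is bounded by two points with the same image must extend comparably far to the left and to the right.

Without this symmetry the theory is incomplete. For contracting Lorenz maps, Brand\~ao \cite{B} classified the topological attractors and found, besides the expected types, a possible Cantor attractor that would come with wandering intervals. A Lorenz map breaks the symmetry in two ways, since it has two critical values and may have two critical exponents. The second difficulty is already present for continuous maps as simple as
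\begin{equation}\label{model}
f(x)=\begin{cases}a-|x|^\alpha & \text{if } x\le0,\\ a-x^\beta& \text{if } x\ge0,\end{cases}\qquad \alpha\ne\beta.
\end{equation}
Whether turning points of this kind permit wandering intervals is an old question, usually attributed to Blokh; see \cite{CD,KS}. To our knowledge it was open even for \eqref{model} with $\alpha=2$ and $\beta=4$.

We answer the question. One asymmetric turning point never produces a wandering interval, whatever the orders, the combinatorics and the number of ordinary critical points. Two asymmetric turning points can produce one, however close their orders $\alpha$ and $\beta$ are. As a consequence, asymmetric unimodal maps have only the classical topological attractors, while an exceptional attractor like the one left open in \cite{B} does occur for continuous maps with two asymmetric turning points.

\section{Statement of the Main Results}

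\begin{Definition}
Let $\mathcal A$ be the class of continuous maps $f$ of a compact interval $X$ into itself that are $C^2$, with $f'\neq0$, outside a finite set of interior points. These are called \emph{critical points}, and each of them must be of one of the following two kinds.
\begin{enumerate}
\item \emph{Ordinary.} Near $c$ the map is $C^2$ and $f(x)=f(c)\pm|\phi(x)|^\gamma$, with $\gamma\ge2$. The sign may depend on the side of $c$.
\item \emph{Asymmetric turning point of orders $(\alpha,\beta)$}, with $1\le\alpha<\beta$. There is $\epsilon\in\{-1,1\}$ such that $f(x)=f(c)+\epsilon|\phi_0(x)|^\alpha$ on one side of $c$ and $f(x)=f(c)+\epsilon|\phi_1(x)|^\beta$ on the other.
\end{enumerate}
Here $\phi,\phi_0,\phi_1$ are local $C^2$ diffeomorphisms that vanish at $c$. The orders are real numbers.
\end{Definition}

A non-degenerate interval $J$ is \emph{wandering} if its iterates are pairwise disjoint and do not converge to a periodic orbit. In this case $|f^n(J)|\to0$, so all points of $J$ have the same $\omega$-limit set $\omega(J)$. We say that $J$ \emph{accumulates} on the points of $\omega(J)$. Topological attractors are understood in Milnor's sense, as in \cite{B,Mi}.

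\begin{maintheorem}\label{A}
Every wandering interval of a map $f\in\mathcal A$ accumulates on at least two distinct asymmetric turning points. In particular, a map in $\mathcal A$ with at most one asymmetric turning point has no wandering intervals.
\end{maintheorem}

No condition is imposed on the Schwarzian derivative or on the critical orbits. Infinitely renormalizable maps of any type are included.

\begin{maintheorem}\label{Bthm}
For any $1\le\alpha<\beta$ there is $f\in\mathcal A$ with the following properties.
\begin{enumerate}
\item $f$ has exactly two asymmetric turning points, both of orders $(\alpha,\beta)$. It is $C^\infty$ elsewhere, and its other critical points are quadratic.
\item $f$ has a wandering interval $J$.
\item $\omega(J)$ is a nowhere dense topological attractor that contains both asymmetric turning points and a repelling fixed point. Thus it is not a periodic orbit, a solenoid or a cycle of intervals.
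\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{Cthm}
Let $f:[0,1]\to[0,1]$ be a map in $\mathcal A$, with $f(0)=f(1)=0$, whose only critical point is a turning point of orders $1<\alpha<\beta$. Suppose that $f$ has no periodic attractor and no interval of periodic points. Then $f$ is topologically conjugate to a quadratic polynomial. Hence it has a single topological attractor $\Lambda$, which is a cycle of intervals or a solenoid, and $\omega(x)=\Lambda$ for a residual set of points $x$.
\end{maintheorem}

The proof of Theorem \ref{A} does not try to recover the usual real bounds. At each closest approach of a wandering interval to the asymmetric point, its image lies between distances $A<B$ from the critical value. We follow the \emph{depth} $t=\log(1/B)$ and the \emph{modulus} $\ell=\log(B/A)$. We first show that $\ell$ is unbounded. Once $\ell$ is large, each return multiplies $\ell$ by essentially the critical order or more, and multiplies $t$ by less. The ratio $t/\ell$ then drops by a definite amount at every return, which is impossible. In Theorem \ref{Bthm} each of the two asymmetric critical orbits escapes through the steeper side of the other turning point. This allows $t$ to grow faster than $\ell$.

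The closest earlier results that we know are the following. Cui and Ding \cite{CD} excluded wandering intervals for asymmetric maps with negative Schwarzian derivative, under summability conditions on the critical orbits. Kozlovski and van Strien \cite{KS} treated the period-doubling combinatorics with $\alpha=1<\beta$, by means of precise scaling laws, and showed that the usual Koebe space is absent there. For discontinuous maps see \cite{B,BPP,MM}; such maps are not considered here. We use closest returns as in \cite{G}, cross-ratios as in \cite{MS89,Y}, and nice intervals as in \cite{Ma,SV}. The treatment of cascades in Proposition \ref{unbounded} is modelled on the natural neighborhoods of \cite{MMS}.

\section{Preliminary Results}

We use three classical facts.
\begin{itemize}
\item \emph{Homterval Lemma} \cite[Ch.~II.3]{MS}. If all iterates of $f$ are monotone on an interval (a \emph{homterval}), then the interval is wandering or each of its points converges to a periodic orbit.
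\item \emph{Contraction Principle} \cite[Ch.~IV.5]{MS}. If $U$ is an interval with $\inf_n|f^n(U)|=0$, then $U$ is wandering or converges to a periodic orbit.
\item A map in $\mathcal A$ whose critical points are all ordinary has no wandering intervals \cite{MMS}, \cite[Ch.~IV, Theorem A]{MS}.
\end{itemize}

Until the end of Section \ref{secmod}, \emph{$f\in\mathcal A$ has exactly one asymmetric turning point $c$}, of orders $(\alpha,\beta)$. We call the two sides of $c$ the $\alpha$-side and the $\beta$-side. By enlarging $X$ and adding quadratic turning points, we may assume that $f(\partial X)\subset\partial X$ and $f(c)\notin\partial X$. The letter $C$ denotes constants that depend only on $f$.

Let $U$ be an open interval and $V$ an interval with $\overline V\subset U$. If $L,R$ are the components of $U\setminus V$, put
$$H(V,U)=\log\Big(1+\frac{|V|}{|L|}\Big)+\log\Big(1+\frac{|V|}{|R|}\Big)=\log\Big(1+\frac{|V||U|}{|L||R|}\Big).$$
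This is the hyperbolic length of $V$ in $U$. It increases with $V$ and decreases with $U$.

Suppose that $U,\dots,f^{n-1}(U)$ contain no critical point and have total length at most $5|X|$. The cross-ratio inequality and the Koebe Principle \cite[Ch.~IV.2--3]{MS} give
\begin{equation}\label{koebe}
H(V,U)\le H(f^nV,f^nU)+C,\qquad \sup_{x,y\in V}\frac{|Df^n(x)|}{|Df^n(y)|}\le Ce^{2H(f^nV,f^nU)}.
\end{equation}
Asymmetry does not affect these estimates. Each $f^j(U)$ lies on one side of $c$, and $x\mapsto x^\gamma$ does not decrease cross-ratios on $(0,\infty)$ when $\gamma\ge1$.

Let $V$ be an interval that does not contain $c$. The local form of $f$ at its critical points gives
\begin{equation}\label{nf1}
|f'(x)|\le C\,\frac{|f(V)|}{|V|}
\end{equation}
for every $x$ on the same side of $c$ as $V$ with $\operatorname{dist}(x,V)\le|V|$. If $V$ contains an ordinary critical point $\zeta$, it also gives
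\begin{equation}\label{nf2}
|f'(x)|\le C\,\frac{|x-\zeta|}{|V|}\,\frac{|f(V)|}{|V|}\qquad(x\in V).
\end{equation}

A \emph{chain} is a sequence of open intervals $U_0,\dots,U_s$ in the interior of $X$ such that $U_j$ is a component of $f^{-1}(U_{j+1})$. Note that $f(\partial U_j)\subset\partial U_{j+1}$. We call the chain \emph{admissible} if $c\notin U_j$ for $j<s$ and no point lies in more than five of the $U_j$.

\begin{Lemma}\label{chain}
Let $U_0,\dots,U_s$ be an admissible chain and $V$ an interval with $\overline V\subset U_0$.
\begin{enumerate}
\item If $f^s|_V$ is monotone, then $H(V,U_0)\le H(f^sV,U_s)+C$.
\item If $H(f^sV,U_s)\le K$, where $K\ge1$, then $|Df^s(x)|\le e^{CK}|f^sV|/|V|$ for $x\in V$.
\item If in addition $Df^s(\zeta)=0$ for some $\zeta\in V$, the bound in (2) holds with the extra factor $|x-\zeta|/|V|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $V_j=f^j(V)$. The number of indices $j<s$ for which $U_j$ contains a critical point is bounded. Between these indices \eqref{koebe} applies. Consider one such index $j$.

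Let $L$ be a component of $U_j\setminus V_j$ with $|L|\le|V_j|$. By \eqref{nf1}, $|f(L)|/|V_{j+1}|\le C|L|/|V_j|$. Also $f(\overline L)$ joins $\overline{V_{j+1}}$ to $\partial U_{j+1}$. Taking the shorter component, we obtain
$$H(V_j,U_j)\le 2H(V_{j+1},U_{j+1})+C.$$
(This is trivial if both components are longer than $V_j$.)

Suppose that $f|_{V_j}$ is monotone. Then the ends of $V_j$ correspond to those of $V_{j+1}$, so each component $L$ of $U_j\setminus V_j$ corresponds to a component $L'$ of $U_{j+1}\setminus V_{j+1}$. If $|L|/|V_j|$ is small, $f(L)$ is too short to cross $V_{j+1}$, and hence $|L'|\le|f(L)|$. In every case
$$1+|V_j|/|L|\le C(1+|V_{j+1}|/|L'|).$$
This proves (1).

Under the hypothesis of (2), the first inequality and \eqref{koebe} give $H(V_j,U_j)\le CK$ for all $j$. So each diffeomorphic stretch has distortion at most $e^{CK}$ on the corresponding $V_j$. Using \eqref{nf1} at the remaining indices, we get $|Df^j|\le e^{CK}|V_j|/|V|$ on $V$ for all $j\le s$. This proves (2).

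For (3), choose $j$ such that $f^j(\zeta)$ is critical. We have just seen that $|f^jx-f^j\zeta|/|V_j|\le e^{CK}|x-\zeta|/|V|$. Use \eqref{nf2} instead of \eqref{nf1} at this index.
\end{proof}

\section{Closest Returns}\label{secret}

In this section and the next we assume that \emph{$f$ has a wandering interval $J$ that accumulates on $c$}. Write $J_n=f^n(J)$.

We may suppose that $J$ is a maximal wandering interval and that no $J_n$ contains a critical point. Indeed, enlarge $J$ to a maximal wandering interval. If some $J_j$ contains a critical point $\zeta$, replace $J$ by a maximal wandering interval containing $J_{j+1}$. A wandering interval that contains a point $f^n(\zeta)$, $n\ge1$, has no iterate containing $\zeta$, so the process stops. Finally we pass to the interior of $J$. By the Contraction Principle,
\begin{equation}\label{max}
\inf_n|f^n(U)|>0\quad\text{for every open interval }U\supset\overline J.
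\end{equation}

Near $f(c)$ we use the signed distance to $f(c)$ as a coordinate, with the sign chosen so that points near $c$ have images with coordinate $\ge0$. For small $s>0$, let $I(s)$ be the interval of points near $c$ that are mapped into $[0,s)$. The two components of $I(s)\setminus\{c\}$ are its \emph{halves}. Their lengths are comparable to $s^{1/\alpha}$ and $s^{1/\beta}$.

No $J_n$ has $c$ as an endpoint, since otherwise disjointness would keep the later iterates away from $c$. Let $n_0$ be the first time that $J_n$ meets a fixed, very small interval $I(s)$. Given $n_k$, define
$$Y_k=J_{n_k+1}=(A_k,B_k),\qquad I_k=I(B_k),$$
and let $n_{k+1}$ be the first $n>n_k$ such that $J_n$ meets $I_k$. Since the iterates of $J$ are disjoint,
$$0<A_{k+1}<B_{k+1}\le A_k<B_k<1,\qquad B_k\to0,$$
and
\begin{equation}\label{only}
J_{n_k}\text{ is the only }J_n\text{ with }n<n_{k+1}\text{ that meets }I_k.
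\end{equation}
Put
$$p_k=n_{k+1}-n_k,\qquad F_k=f^{p_k-1},\qquad t_k=\log(1/B_k),\qquad \ell_k=\log(B_k/A_k).$$
Let $I_k^+$ be the half of $I_k$ that contains $J_{n_{k+1}}=F_k(Y_k)$. Let $W_k$ be the component of $F_k^{-1}(I_k^+)$ that contains $Y_k$. It contains $\overline{Y_k}$.

\begin{Lemma}\label{step}
Let $U_j\supset J_j$, for $n_k<j\le n_{k+1}$, be the chain that ends in $I_k$.
\begin{enumerate}
\item The intervals $U_j$ are pairwise disjoint. In particular the chain is admissible.
\item $W_k\subset(0,B_{k-1})$ for $k\ge1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) If two of the intervals meet, then some $U_j$ with $n_k<j<n_{k+1}$ meets $I_k$. As $J_j$ lies outside $I_k$, the interval $U_j$ contains a point of $\partial I_k$. Hence $U_{j+1}$ meets $Y_k$, and so $J_{n_k+n_{k+1}-j}$ meets $I_k$. This contradicts \eqref{only}.

(2) Suppose that $0\in W_k$. Then $f^{p_k}(\overline{I_k})$ is a compact subset of $I_k^+$. By (1), all visits of $J$ to $I_k$ after time $n_k$ lie in this compact set. This is impossible, because $c\in\omega(J)$.

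Suppose next that $W_k$ meets $Y_{k-1}$. Then $J_{n_{k-1}+p_k}$ meets $I_k$, so $p_k=p_{k-1}$ by \eqref{only}. Thus $F_k$ maps $Y_{k-1}$ onto $J_{n_k}$, and it sends an endpoint of $Y_{k-1}$ into $\partial I_k$. That endpoint is not in $W_k$.
\end{proof}

An interval $I(s)$ is \emph{nice} if the forward orbit of its boundary does not enter it.

\begin{Lemma}\label{nice}
There are infinitely many $k$ with $p_{k-1}\ne p_k$. For each of them there is $s\in[B_k,A_{k-1}]$ such that $I(s)$ is nice and $W_k\subset(0,s)$. The chain along $J_0,\dots,J_{n_k}$ that ends in $I(s)$ is pairwise disjoint.
\end{Lemma}

\begin{proof}
If $p_k$ were eventually constant, $c$ would be periodic and $J$ would converge to its orbit. This gives the first claim.

For small $y>0$, let $r(y)\le\infty$ be the least $j\ge1$ with $f^{j-1}(y)\in I(y)$. Thus $I(y)$ is nice exactly when $r(y)=\infty$. Suppose that $r(y)<\infty$. No earlier iterate of $y$ lies on $\partial I(y)$, since $y$ would then be periodic and would never enter $I(y)$. So $r$ is constant near $y$. Now $r=p_k$ on $Y_k$ and $r=p_{k-1}$ on $Y_{k-1}$. If these values differ, then $r(s)=\infty$ for some $s\in[B_k,A_{k-1}]$.

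Since $F_k(s)\notin I(s)\supset I_k$, we have $s\notin W_k$, and so $W_k\subset(0,s)$. By \eqref{only}, $n_k$ is the first time that $J$ enters $I(s)$. An earlier element of the chain that met $I(s)$ would therefore contain a point of $\partial I(s)$, contradicting niceness. Hence the chain is disjoint.
\end{proof}

\section{The Moduli of the Closest Returns}\label{secmod}

\begin{Proposition}\label{unbounded}
The sequence $\ell_k$ is unbounded.
\end{Proposition}

\begin{proof}
Suppose that $\ell_k\le M$ for all $k$. There are then arbitrarily large $i$ with $\ell_i\le2\ell_{i-1}$. For such $i$,
$$A_i\ge e^{-M}|Y_i|,\qquad B_{i-1}-B_i\ge|Y_{i-1}|\ge A_{i-1}\ell_{i-1}\ge B_i\ell_i/2\ge|Y_i|/2.$$
Let $N_\delta$ be the open interval obtained by extending $Y_i$ by $\delta|Y_i|$ on each side. For small $\delta$, the quantity $H(N_{2\delta},(0,B_{i-1}))$ is bounded in terms of $M$. Let $U_j\supset J_j$, for $0\le j\le n_i+1$, be the chain that ends in $N_\delta$, and put $p=p_{i-1}$. We will show that this chain is admissible for some $\delta$ independent of $i$.

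By Lemma \ref{step}(2) and backward induction,
\begin{equation}\label{inW}
U_{n_h+1}\subset W_h\qquad(1\le h<i).
\end{equation}

\emph{Claim. If $\delta$ is small, then $U_{n_{i-1}+1}$ does not contain $\overline{Y_i}$.}

Otherwise $Y'=f^p(Y_i)$ lies in $N_\delta$. It is an iterate of $J$ disjoint from $Y_i$, so $|Y'|\le\delta|Y_i|$. Let $V'\subset N_{2\delta}$ be the open interval with the same center as $Y'$ and three times its length. Let $V\supset Y_i$ be the corresponding component of $f^{-p}(V')$.

The chain from $W_{i-1}$ to $(0,B_{i-1})$ is admissible by Lemma \ref{step}, and it contains the chain from $V$ to $V'$. By Lemma \ref{chain}(1), $H(Y_i,V)\le C$, so $V\supset\overline{N_{2\delta}}$ if $\delta$ is small. By Lemma \ref{chain}(2), $|Df^p|\le C(M)\delta$ on $V$. Hence $f^p$ contracts $\overline{N_{2\delta}}$ into itself, and $J$ converges to a periodic orbit. This contradiction proves the Claim. We now fix $\delta$.

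Let $k\le i-1$ be the largest index with $p_{k-1}\ne p_k$; it exists when $i$ is large. Then $p_k=\dots=p_{i-1}=p$. We assert that
\begin{equation}\label{above}
U_{n_h+1}\subset(A_{h+1},B_{h-1})\qquad(k\le h\le i-1).
\end{equation}
The upper bound follows from \eqref{inW}. For $h=i-1$ the lower bound is the Claim. For smaller $h$, the map $f^p$ sends $Y_{h+1}$ onto $Y_{h+2}$. So it sends an endpoint of $Y_{h+1}$ to $A_{h+2}$, which is not in $U_{n_{h+1}+1}$ by induction. That endpoint is not in $U_{n_h+1}$, and \eqref{above} follows.

Consider the indices $n_k<j\le n_i$. If $n_h<j<n_{h+1}$, then $U_j$ is disjoint from $I_h\supset I_{i-1}$, by \eqref{inW} and Lemma \ref{step}(1). If $j=n_h$ with $h\le i-3$, then $U_j$ is disjoint from $I_{i-1}$ by \eqref{above}. Thus at most three of these intervals meet $U_{n_i}\subset I_{i-1}$. It follows that at most three of them have a common point, as we see by iterating until the last one reaches $U_{n_i}$. None of them contains $c$, because $0\notin U_{n_h+1}$.

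For $j\le n_k$, the intervals $U_j$ lie in the disjoint chain of Lemma \ref{nice}, and they do not contain $c$ either. The whole chain is therefore admissible.

By Lemma \ref{chain}(1), $H(J,U_0)$ is bounded independently of $i$. Hence a fixed neighborhood of $\overline J$ is mapped into $(0,B_{i-1})$ for arbitrarily large $i$. This contradicts \eqref{max}.
\end{proof}

Let $\gamma_k\in\{\alpha,\beta\}$ be the order of $c$ on the side that contains $J_{n_{k+1}}$.

\begin{Proposition}\label{drift}
There are constants $\kappa,L_0>0$ such that, if $k\ge1$ and $\ell_k\ge L_0$, then
$$\gamma_k>1,\qquad \ell_{k+1}\ge\gamma_k(\ell_k-C),\qquad t_{k+1}\le\gamma_k(t_k-\kappa\ell_k+C).$$
\end{Proposition}

\begin{proof}
We omit the index $k$ from $A,B,Y,F,\ell,\gamma$. Let $a<b$ be the distances from $c$ to the endpoints of $J'=J_{n_{k+1}}$. Then
\begin{equation}\label{ab}
\ell_{k+1}=\gamma\log(b/a)+O(1),\qquad t_{k+1}=\gamma\log(1/b)+O(1),\qquad b^\gamma\le CA=Ce^{-\ell}B.
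\end{equation}
In particular $|I_k^+|\ge2b$ when $L_0$ is large. Since $0\notin W_k$, Lemma \ref{chain}(1) gives
$$\ell\le H(Y,W_k)\le H(J',I_k^+)+C\le\log(b/a)+C.$$
This proves the estimate for $\ell_{k+1}$. By \eqref{ab}, the other two assertions follow from
\begin{equation}\label{expand}
b\ge e^{\kappa\ell}B.
\end{equation}
Suppose that \eqref{expand} fails. We obtain a contradiction by taking first $\kappa$ small and then $L_0$ large.

\emph{Step 1: $I_k$ returns into itself, with controlled derivative.} Since $\alpha\ge1$, both halves of $I_k$ have length at least $B/C\ge e^{-\kappa\ell}b/C$. Extend $J'$ on both sides by a small fixed multiple of $e^{-\kappa\ell}b$. We get an open interval $V'\subset(c-2b,c+2b)$ with
$$H(J',V')\le2\kappa\ell+C,\qquad H(V',I_k)\le2\kappa\ell+C.$$
Let $V\supset Y$ be the component of $F^{-1}(V')$. By Lemmas \ref{step}(1) and \ref{chain}(1), $H(Y,V)\le2\kappa\ell+C<\ell$. This forces $0\in V$. Therefore $g=f\circ F$ maps $[0,B]$ into itself. By Lemma \ref{chain}(2), on $[0,B]$ we have
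\begin{equation}\label{lip}
|F'|\le e^{C(\kappa\ell+1)}\,\frac bB\le\Lambda,\qquad |g'|\le\Lambda,\qquad\text{where }\Lambda=e^{C'(\kappa\ell+1)}
\end{equation}
and $C'$ depends only on $f$. At a corner of $g$ we use one-sided derivatives. The map $g$ cannot be a contraction of $[0,B]$, since $J$ does not converge to a periodic orbit.

Let $\gamma_*$ be the smallest of the orders $\alpha,\beta$ that exceeds $1$. By \eqref{ab}, $b\le Ce^{-\ell/\beta}$. So, whenever $F(y)$ lies on a side of order greater than $1$,
\begin{equation}\label{small}
|g'(y)|\le\varepsilon:=C\Lambda e^{-(\gamma_*-1)\ell/\beta}.
\end{equation}
We choose $\kappa$ and $L_0$ so that $\varepsilon\Lambda<1$. If $\alpha>1$, then \eqref{small} shows that $g$ is a contraction, and we are done.

\emph{Step 2: the case $\alpha=1$.} If $J'$ lies on the $\alpha$-side, then $b/B\le Ce^{-\ell}$ by \eqref{ab}. If $F$ has a critical point in $[0,A]$, then Lemma \ref{chain}(3) improves \eqref{lip} on $[0,A]$ by the factor $A/B=e^{-\ell}$. In the first case \eqref{lip} makes $g$ a contraction. So $J'$ lies on the $\beta$-side, \eqref{small} holds on $Y$, and in the second case $g$ is again a contraction.

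Thus $F$ is monotone on $[0,B]$. Its image meets the $\alpha$-side, for otherwise \eqref{small} would hold everywhere. Hence $F(\xi)=c$ for some $\xi\in(0,A)$. On $[0,\xi]$ the map $g$ decreases from $D=g(0)$ to $0$. On $[\xi,B]$ it increases from $0$, with slope at most $\varepsilon$.

If $D\le\xi$, then $g$ maps $[0,\xi]$ monotonically into itself. If $D>\xi$, put $E=(D-\xi)/\Lambda$. By \eqref{lip}, $g\ge\xi$ on $[0,E]$. So $E<\xi$, and $g$ maps $[0,E]$ monotonically into $[\xi,D]$. Moreover $g$ maps $[\xi,D]$ monotonically into $[0,\varepsilon(D-\xi)]\subset[0,E]$.

In both cases an iterate of $f$ maps some non-degenerate interval $[0,E']$ monotonically into itself. Every point of this interval converges to a periodic orbit. But it contains $Y_m$ for large $m$, which is a contradiction. This proves \eqref{expand}.
\end{proof}

\section{A Map with Two Asymmetric Turning Points}\label{secex}

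Fix $1\le\alpha<\beta$. The notation of this section is independent of that of Sections \ref{secret} and \ref{secmod}.

The wandering interval will visit three turning points $P,Q,Z$ in cyclic order. It passes $P$ and $Q$ on their $\beta$-sides. The critical orbits that travel with it are placed on the $\alpha$-sides, where they separate from it and can be steered again. The passage near $Z$ makes the interval much smaller, with bounded distortion.

\subsection{The family of maps}
Let $X=[-1,11]$, $P=5$, $Q=6$, $Z=7$, and $z_j=3+2\cdot10^{-j}$ for $j\ge1$. Let $\gamma=2^m$, with $m$ to be chosen, and take points $Z=Z_1<\dots<Z_m<9$. Define
$$f_0(x)=10x\ \text{ on }[0,1],\qquad f_0(x)=2-x\ \text{ on }[\tfrac32,2],\qquad f_0(x)=x-3\ \text{ on }[3,\tfrac72].$$
For small $x\ge0$, define
\begin{gather*}
f_0(P-x)=z_1-x^\alpha,\quad f_0(P+x)=z_1-x^\beta,\\
f_0(Q-x)=z_2-x^\alpha,\quad f_0(Q+x)=z_2-x^\beta,\\
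f_0(Z_i\pm x)=Z_{i+1}+x^2\quad(i<m),\qquad f_0(Z_m\pm x)=z_3-x^2.
\end{gather*}
Thus $f_0^m(Z+x)=z_3-x^\gamma$ for small $x$. Extend $f_0$ to a map of $X$ into itself that is $C^\infty$ away from $P$ and $Q$, and whose other critical points are interior, quadratic and finite in number.

Let $\chi$ be a $C^\infty$ function supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$. We consider the maps
$$f(x)=f_0(x)+\sum_{j\ge1}\varepsilon_j\,\chi\big(10^j(x-z_j)\big),\qquad|\varepsilon_j|\le\varepsilon_*10^{-j^2}.$$
The bumps have disjoint supports in $(3,\frac72)$. If $\varepsilon_*\le\frac14$ is small, every such $f$ satisfies item (1) of Theorem \ref{Bthm}.

If $N\ge j+2$ and $0<10^Nu\le10$, then
\begin{equation}\label{route}
f^{N+2}(z_j-\varepsilon_j-u)=10^Nu.
\end{equation}
Indeed, the orbit passes successively through $2\cdot10^{-j}-u$, $2-10^ju$ and $10^ju$.

For $j\equiv1,2,0\pmod3$, put $c_j=P,Q,Z$ and $v_j=z_1,z_2,z_3$, respectively. We will construct increasing $C^1$ functions $h_j:[0,r_j]\to\mathbb R$ with $h_j(0)=0$, integers $N_j$ and small numbers $s_j$. Write
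$$x_j(y)=s_j+10^{N_j}h_j(y).$$
Afterwards we will choose the $\varepsilon_j$ so that an iterate of $f$ sends $v_j-y$ to $c_{j+1}+x_j(y)$.

\subsection{The constants}
Choose $\kappa\in(0,1)$ so small that, with $\eta=\kappa^2/10$,
\begin{equation}\label{kappa}
\alpha(1+\eta)+2\kappa\le\beta.
\end{equation}
This is where we use $\alpha<\beta$. The induction below produces a constant $C_1\ge1$ that depends only on $\alpha$ and $\beta$. Choose $M>\max\{2C_1,(\beta+1)/\eta\}$, then $\gamma=2^m\ge3(M+1)/\kappa^2$, and finally a very small $\rho_0>0$. Put
$$\rho_k=\rho_0^{M^k},\qquad\Delta_k=\gamma C_1^k.$$

At stage $k$ we write $\rho=\rho_k$ and $\hat\rho=\rho^M$. The notation $A\approx B$ means $|\log(A/B)|\le C\Delta_k$, where $C$ depends only on $\alpha$ and $\beta$. Note that $\gamma2^\gamma\approx1$. Given $C$ and $\theta>0$, we have $e^{C\Delta_k}\le\rho_k^{-\theta}$ for all $k$ once $\rho_0$ is small. So strict inequalities between exponents of $\rho$ are not affected by these errors.

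\subsection{The induction}
At the start of stage $k\ge0$, put $i=3k+1$. We are given $h_i,h_{i+1},h_{i+2}$ and numbers $a_k<b_k$ such that
\begin{equation}\label{hyp}
\begin{gathered}
e^{-\Delta_k}\le r_jh_j'\le e^{\Delta_k}\quad(i\le j\le i+2),\qquad e^{-\Delta_k}\rho\le a_k<b_k\le e^{\Delta_k}\rho,\\
\rho^{2\eta}\le r_i,r_{i+1}\le1,\qquad\rho^{\eta\gamma}\le r_{i+2}\le1.
\end{gathered}
\end{equation}
In particular $h_j(y)\approx y/r_j$. For $k=0$ take $h_j(y)=y$, $r_j=1$, $a_0=\rho_0/2$ and $b_0=\rho_0$.

New functions are produced by the following operation, which we call the \emph{exit of $l$ through $j$}. Let $G>0$ satisfy $G^\alpha\le r_j$. Choose an integer $N'_l$ with $4\le10^{N_l'}h_j(G^\alpha)<40$. By the Intermediate Value Theorem there is $g\le G$ with
$$10^{N_l'}h_j(g^\alpha)=z_l.$$
It satisfies $g\approx G$ and $10^{N_l'}\approx r_jg^{-\alpha}$. Given an increasing $C^1$ bijection $\xi:[0,r_l]\to[-g,-g/2]$ with $\xi'\approx g/r_l$, we set
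\begin{equation}\label{exit}
h_l(y)=z_l-10^{N_l'}h_j\big(|\xi(y)|^\alpha\big).
\end{equation}
Then $h_l(0)=0$, and the chain rule gives $h_l'\approx1/r_l$.

\emph{From $P$ to $Q$.} Choose $N_i$ with $10^{N_i}\approx r_i\rho^{\kappa-\beta}$, so that $x_i'\approx\rho^{\kappa-\beta}$. Take $g_1\approx\rho^{\kappa(1+\eta)}$ for the exit of $i+3$ through $i+1$, and put $s_i=-g_1$. Define $r_{i+3}$ by $x_i(r_{i+3})=-g_1/2$, and define $h_{i+3}$ by \eqref{exit} with $\xi=x_i$. We have
$$r_{i+3}\approx\rho^{\beta+\kappa\eta}.$$
The numbers $a'=x_i(a_k^\beta)$ and $b'=x_i(b_k^\beta)$ are positive and $\approx\rho^\kappa$, because $g_1$ is of smaller order.

\emph{From $Z$ to $P$.} Take $g_2\approx\hat\rho^{\,1+\eta}$ for the exit of $i+4$ through $i+3$. Take $g_3\approx\hat\rho\rho^{-\kappa^2/2}$ for the exit of $i+5$ through $i+3$. Put $s_{i+2}=-g_3$, and choose $N_{i+2}$ with
$$10^{N_{i+2}}\approx g_3r_{i+2}\rho^{-\gamma\kappa^2/2}.$$
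Define $\delta>0$ by $x_{i+2}(\delta^\gamma)=-g_2$, and $r_{i+5}$ by $x_{i+2}(r_{i+5})=-g_3/2$. Then
$$\delta^\gamma\approx r_{i+5}\approx\rho^{\gamma\kappa^2/2},\qquad\delta\approx\rho^{\kappa^2/2}.$$
Define $h_{i+5}$ by \eqref{exit} with $\xi=x_{i+2}$. On $[0,\delta]$ the function $\psi(x)=x_{i+2}((\delta+x)^\gamma)$ satisfies
$$\psi(0)=-g_2,\qquad\psi'\approx g_3/\delta\approx\hat\rho\rho^{-\kappa^2}.$$
Here $\gamma$ contributes only a factor between $1$ and $\gamma2^\gamma$. No error term is raised to the power $\gamma$ or $M$.

\emph{From $Q$ to $Z$.} Put $s_{i+1}=\delta$, and choose $N_{i+1}$ with $10^{N_{i+1}}\approx r_{i+1}\rho^{\kappa(\kappa-\beta)}$. Let
$$\Psi(y)=\psi\big(10^{N_{i+1}}h_{i+1}(y)\big)=x_{i+2}\big(x_{i+1}(y)^\gamma\big).$$
This is defined on $[0,b'^\beta]$, since $10^{N_{i+1}}h_{i+1}(b'^\beta)\approx\rho^{\kappa^2}$ is smaller than $\delta$. We have $\Psi(0)=-g_2$ and $\Psi'\approx\hat\rho\rho^{-\kappa\beta}$. Hence
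$$a_{k+1}=\Psi(a'^\beta),\qquad b_{k+1}=\Psi(b'^\beta)$$
are positive and $\approx\hat\rho$. Define $r_{i+4}$ by $\Psi(r_{i+4})=-g_2/2$, and define $h_{i+4}$ by \eqref{exit} with $\xi=\Psi$. We have
$$r_{i+4}\approx\hat\rho^{\,\eta}\rho^{\kappa\beta}.$$

All the functions have been evaluated inside their domains. Indeed, up to the errors, the arguments of $h_i$ and $h_{i+1}$ are at most $\rho^\kappa$, those of $h_{i+2}$ are at most $\rho^{\gamma\kappa^2/2}$, and those of $h_{i+3}$ are at most $\rho^{M-1}$.

Since $M\eta>\beta+1$, the numbers $r_{i+3},r_{i+4},r_{i+5}$ satisfy the bounds in \eqref{hyp} with $\hat\rho$ in place of $\rho$. Let $C_1$ be the largest of the finitely many constants implicit in the relations $\approx$ above. Then all of \eqref{hyp} holds for $k+1$. This completes the induction.

\subsection{Choice of the perturbation}
Put $e_1=e_2=e_3=0$. If $l$ exits through $j$, put $e_l=10^{N_l'-N_j}(c_{j+1}+s_j)$. Define
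$$\varepsilon_j=-e_j-10^{-N_j}(c_{j+1}+s_j).$$
By \eqref{kappa}, and up to the errors,
$$e_{i+3}\approx g_1^{-\alpha}\rho^{\kappa(\beta-\kappa)}\le\rho^{\kappa^2},\qquad e_{i+4},\,e_{i+5}\le g_2^{-\alpha}\hat\rho^{\,\beta-\kappa}\le\hat\rho^{\,\kappa}.$$
By \eqref{hyp} and the choice of $M$ and $\gamma$, every integer $N=N_j$ or $N=N_l'$ chosen at stage $k$ satisfies $10^{-N}\le\rho_k^{\kappa/2}$. The sequence $\rho_k$ decreases doubly exponentially. Hence, for small $\rho_0$,
$$|\varepsilon_j|\le\varepsilon_*10^{-j^2},\qquad 0\le e_j\le1,\qquad N_j,\,N_j'\ge 2j+2.$$
Let $f$ be the map given by these $\varepsilon_j$.

\begin{Lemma}\label{realize}
For each $j$ there is an iterate of $f$ that sends $v_j-y$ to $c_{j+1}+x_j(y)$ for all $y\in[0,r_j]$ with $|x_j(y)|\le1$.
\end{Lemma}

\begin{proof}
We show by induction that some iterate of $f$ acts as
\begin{equation}\label{star}
v_j-y\longmapsto z_j+e_j-h_j(y),\qquad y\in[0,r_j].
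\end{equation}
For $j\le3$ this is the identity map.

Suppose that \eqref{star} holds for $j$. Its right side equals $z_j-\varepsilon_j-u$, with $u=h_j(y)+10^{-N_j}(c_{j+1}+s_j)>0$. By \eqref{route}, for each $N\ge j+2$ some iterate acts as
\begin{equation}\label{land}
v_j-y\longmapsto10^Nh_j(y)+10^{N-N_j}(c_{j+1}+s_j)
\end{equation}
wherever the right side is at most $10$. Taking $N=N_j$ gives the assertion of the lemma for $j$.

Now let $l\ge4$ exit through $j$. Note that $l-3<j<l$ and $v_l=v_{l-3}$. By the lemma for the indices $l-3,\dots,j-1$, an iterate of $f$ sends $v_l-y$ to $c_j+\xi(y)$, with $\xi$ as in \eqref{exit}. This point lies on the $\alpha$-side of $c_j$, so its image is $v_j-|\xi(y)|^\alpha$. Apply \eqref{land} with $N=N_l'$. We arrive at $z_l-h_l(y)+e_l$, which is less than $10$. This is \eqref{star} for $l$.
\end{proof}

\section{Proof of Theorems \ref{A}, \ref{Bthm} and \ref{Cthm}}

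\begin{proof}[Proof of Theorem \ref{A}]
Suppose that a wandering interval $J$ accumulates on at most one asymmetric turning point. After replacing $J$ by an iterate, we may assume that its orbit avoids a neighborhood of every asymmetric turning point outside $\omega(J)$. Modify $f$ in these neighborhoods so that those turning points become quadratic. The interval $J$ is still wandering. By \cite{MMS}, an asymmetric turning point must remain. So we are in the setting of Sections \ref{secret} and \ref{secmod}.

By Proposition \ref{unbounded}, we can choose $k_0\ge1$ with $\ell_{k_0}$ as large as we wish. By Proposition \ref{drift} and induction, $\ell_k$ then grows at least geometrically for $k\ge k_0$, and
$$\ell_{k+1}\ge\gamma_k\ell_k(1-C/\ell_k),\qquad 0<t_{k+1}\le\gamma_k(t_k-\kappa\ell_k/2).$$
The products $\Pi_k=\prod_{k_0\le j<k}(1-C/\ell_j)$ decrease to a limit $\Pi>0$. Dividing the second inequality by the first, we get
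$$\Pi_{k+1}\frac{t_{k+1}}{\ell_{k+1}}\le\Pi_k\frac{t_k}{\ell_k}-\frac{\kappa\Pi}{2}\qquad(k\ge k_0).$$
This is impossible for a sequence of positive numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bthm}]
Let $f$ be the map of Section \ref{secex}, and put $T_k=(P+a_k,P+b_k)$. By Lemma \ref{realize}, an iterate of $f$ acts on $T_k$ by
$$P+x\longmapsto P+\Psi\big(x_i(x^\beta)^\beta\big),$$
where $i=3k+1$ and $\Psi$ is the function of stage $k$. This is a homeomorphism onto $T_{k+1}$. Hence $J=T_0$ is a homterval.

The orbit of every point of $J$ accumulates on $P$ and $Q$. Since $N_j-j\to\infty$, it also accumulates on the repelling fixed point $0$. So it does not converge to a periodic orbit, and $J$ is wandering by the Homterval Lemma.

The set $\omega(J)$ is disjoint from the open intervals $f^n(J)$, so it has empty interior. Its basin contains $J$, and no point of $J$ lies in the basin of a smaller closed invariant set. Thus $\omega(J)$ is a topological attractor.
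\end{proof}

\begin{proof}[Proof of Theorem \ref{Cthm}]
By Theorem \ref{A}, the Homterval Lemma and the hypotheses, $f$ has no homtervals. Therefore distinct points have distinct itineraries. If the itinerary of $f(c)$ were periodic, then $f(c)$, and hence $c$, would be periodic. Since $\alpha>1$, the orbit of $c$ would be a periodic attractor. So the kneading sequence of $f$ is not periodic.

The quadratic family is full \cite[Ch.~II.4]{MS}, so some quadratic polynomial $q$ has the same kneading sequence as $f$. As this sequence is not periodic, $q$ has no periodic attractor and no homtervals \cite{G}. Two unimodal maps without homtervals and with the same kneading sequence are conjugate \cite[Ch.~II.3]{MS}. The description of the attractor is invariant under conjugacy, and it holds for $q$ by \cite{G,Mi}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} A. M. Blokh and M. Lyubich, \emph{Non-existence of wandering intervals and structure of topological attractors of one-dimensional dynamical systems 2. The smooth case}, Ergodic Theory Dynam. Systems 9 (1989).
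\bibitem{B} P. Brand\~ao, \emph{Topological attractors of contracting Lorenz maps}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1409--1433.
\bibitem{BPP} P. Brand\~ao, J. Palis and V. Pinheiro, \emph{On the finiteness of attractors for one-dimensional maps with discontinuities}, arXiv:1401.0232.
\bibitem{CD} H. Cui and Y. Ding, \emph{Wandering intervals and absolutely continuous invariant probability measures of interval maps}, arXiv:0912.1469.
\bibitem{G} J. Guckenheimer, \emph{Sensitive dependence to initial conditions for one dimensional maps}, Comm. Math. Phys. 70 (1979).
\bibitem{KS} O. Kozlovski and S. van Strien, \emph{Asymmetric unimodal maps with non-universal period-doubling scaling laws}, Comm. Math. Phys. 379 (2020).
\bibitem{L} M. Lyubich, \emph{Non-existence of wandering intervals and structure of topological attractors of one-dimensional dynamical systems 1. The case of negative Schwarzian derivative}, Ergodic Theory Dynam. Systems 9 (1989).
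\bibitem{Ma} M. Martens, \emph{Distortion results and invariant Cantor sets of unimodal maps}, Ergodic Theory Dynam. Systems 14 (1994).
\bibitem{MM} M. Martens and W. de Melo, \emph{Universal models for Lorenz maps}, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem{MMS} M. Martens, W. de Melo and S. van Strien, \emph{Julia--Fatou--Sullivan theory for real one-dimensional dynamics}, Acta Math. 168 (1992), 273--318.
\bibitem{MS89} W. de Melo and S. van Strien, \emph{A structure theorem in one dimensional dynamics}, Ann. of Math. 129 (1989).
\bibitem{MS} W. de Melo and S. van Strien, \emph{One-Dimensional Dynamics}, Springer, 1993.
\bibitem{Mi} J. Milnor, \emph{On the concept of attractor}, Comm. Math. Phys. 99 (1985).
\bibitem{SV} S. van Strien and E. Vargas, \emph{Real bounds, ergodicity and negative Schwarzian for multimodal maps}, J. Amer. Math. Soc. 17 (2004), 749--782.
\bibitem{Y} J.-C. Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris 298 (1984).
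\end{thebibliography}

\end{document}
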